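\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cA}{\mathscr A}
\newcommand{\cO}{\mathscr O}
\newcommand{\fF}{\mathfrak F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Point objects on K3 surfaces}
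\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the point objects and the spherical objects in the derived category of a complex projective K3 surface of any Picard rank, provided that no two roots of its Mukai lattice have product $1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective K3 surface over $\C$, with bounded derived category $D(X)$ and Mukai lattice $N=\Z\oplus\NS(X)\oplus\Z$. This lattice is even of signature $(2,\rho)$, where $\rho$ is the Picard rank, and $(v(E),v(F))=-\chi(E,F)$. A \emph{root} is a vector of square $-2$.

We call $F\in D(X)$ \emph{simple} if $\Ext^i(F,F)=0$ for $i<0$ and $\Hom(F,F)=\C$. Then $\dim\Ext^1(F,F)=v(F)^2+2$. A simple object is \emph{spherical} if this dimension is $0$, and a \emph{point object} if it is $2$.

On an abelian variety of dimension $d$, de Jong and Olsson \cite{dJO} proved that the simple objects with $\dim \Ext^1\le d$ are shifts of semi-homogeneous bundles on translates of abelian subvarieties. They used the positive-dimensional group of autoequivalences. A K3 surface has no such group, and spherical twists produce examples with arbitrarily many cohomology sheaves, so one can only hope for a classification up to equivalence. We obtain one under the following assumption:
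\begin{equation*}\tag{$*$}
\text{no two roots $\delta,\delta'\in N$ satisfy $(\delta,\delta')=1$.}
\end{equation*}
Write $\Stab^\dagger(X)$ for Bridgeland's component of the space of stability conditions \cite{Bri08}.

\begin{thm}\label{T:main}
Assume $(*)$, and let $F\in D(X)$ be simple with $\dim\Ext^1(F,F)\le 2$.
\begin{enumerate}
\item[(i)] If $F$ is a point object, then
$$F\simeq\Phi(\cO_y)$$
for a twisted K3 surface $(Y,\alpha)$, an equivalence $\Phi:D(Y,\alpha)\to D(X)$, and a closed point $y\in Y$.
\item[(ii)] If $F$ is spherical, then $F$ is stable for some $\sigma\in\Stab^\dagger(X)$. Every spherical object with Mukai vector $v(F)$ is the image of $F$ under an autoequivalence acting trivially on $H^*(X,\Z)$. In particular, $\Aut D(X)$ has finitely many orbits on spherical objects.
\end{enumerate}
\end{thm}

Of course every $\Phi(\cO_y)$ is a point object. The theorem is the extreme case of a statement about all simple objects. A stability condition is \emph{normalized} if its central charge is $(x+\ii y,-)$ with $x,y\in N_\R$ orthonormal. The \emph{mass} $m_\sigma(F)$ is the sum of $|Z(A)|$ over the Harder--Narasimhan (HN) factors $A$ of $F$. For normalized $\sigma$ one always has $m_\sigma(F)^2\ge v(F)^2$.

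\begin{thm}\label{T:mass}
Assume $(*)$. For every simple $F\in D(X)$,
$$\inf_\sigma\, m_\sigma(F)^2\le\max\{2v(F)^2,0\},$$
where $\sigma$ runs through the normalized elements of $\Stab^\dagger(X)$.
\end{thm}

\begin{example}
Condition $(*)$ holds if $\rho=1$, because two roots with product $1$ span a negative definite plane. It also holds if $\NS(X)=L(2)$ for an even lattice $L$. In that case every root $(r,D,s)$ has $r$ and $s$ odd, so any two roots have even product. By \cite[2.9]{Mor} this gives examples for each even lattice $L$ of signature $(1,\rho-1)$ with $\rho\le10$.

One of them is the K3 cover $X$ of a very general Enriques surface $W$. An exceptional object on $W$ pulls back to a spherical object, and every $\sigma\in\Stab^\dagger(X)$ induces a stability condition on $W$ \cite[1.2]{MMS}. Hence every exceptional object of $D(W)$ is stable for some stability condition.
\end{example}

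\begin{rem}
We expect \ref{T:main} to hold for all projective K3 surfaces, but we do not prove this. The restriction is a real one: $(*)$ fails whenever $X$ contains a smooth rational curve. It is used in \ref{P:setup} and in \ref{P:step3}. The basic inequality \ref{P:morse} does not depend on it.
\end{rem}

\begin{rem}
The study of rigid and semirigid objects on K3 surfaces goes back to Mukai \cite{Muk}. For $\rho=1$ the conclusions of \ref{T:main} are due in substance to Bayer and Bridgeland \cite{BB}, who use a flow decreasing the range of phases of an object. Their flow relies on the cone of negative vectors in $N_\R$ being disconnected, which fails for $\rho>1$. K3 categories with at most one spherical object are treated in \cite{HMS08}, and Kleinian singularities in \cite{IU,BDL,HW}. We know of no earlier classification on a projective K3 surface with $\rho>1$, and of no earlier case of \ref{T:mass} with $v(F)^2>0$.

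Normalized masses at boundary points of the stability space, and their gradient flows, appear in the work of Fan, Lee and Li \cite{FLL}. They deduce the contractibility of $\Stab^\dagger(X)$ from a convexity property whose proof they announce. Their flow is attached to spherical objects already known to become massless. We must show that an arbitrary spherical object does so, and we do not use convexity.
\end{rem}

\subsection{Idea of the proof}
We minimize the mass of $F$. If $F$ has HN factors $F_\phi$, the gradient of the mass is $w=\sum e^{\ii\pi\phi}v(F_\phi)$. Following the cancellations in the spectral sequence from $\bigoplus\Ext^*(F_\phi,F_\psi)$ to $\Ext^*(F,F)$, we prove
$$(w,\bar w)\le v(F)^2.$$
At a critical point $w$ lies in the complexification of a positive plane, so there are none when $v(F)^2\le0$.

The difficulty is that the mass has corners where a spherical object $S$ becomes massless, and a minimum could sit there. We show that the corner is produced by cancellations in $\Ext^*(S,F)$. Composing through $S$ turns these into cancellations in $\Ext^*(F,F)$, and the resulting gain in the inequality is enough to continue the descent.

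Section \ref{S:stab} fixes notation and section \ref{S:limits} describes the boundary points. The inequalities are proved in section \ref{S:morse}. We deduce \ref{T:mass} in section \ref{S:descent} and \ref{T:main} in section \ref{S:proof}.

\section{Stability conditions}\label{S:stab}

\begin{pg}
Let $\cQ$ be the set of $\Omega=x+\ii y\in N_\C$ with $x,y$ orthonormal and oriented as in \cite{Bri08}. We write $Z=(\Omega,-)$ and $P=\R x+\R y$. The formula
$$\|u\|^2=2|Z(u)|^2-(u,u)$$
defines a Euclidean norm on $N_\R$, with $|(u,u')|\le\|u\|\|u'\|$. The manifold $\cQ$ is homogeneous with compact stabilizers. Every $\eta\in P^\perp\otimes\C$ is tangent to $\cQ$ at $\Omega$, and we fix a complete invariant metric in which its squared length is $-(\eta,\bar\eta)$.

From now on stability conditions are normalized unless stated otherwise. By \cite[1.1]{Bri08}, those in $\Stab^\dagger(X)$ form a normal covering of the complement in $\cQ$ of the hyperplanes orthogonal to roots. The deck transformations are autoequivalences acting trivially on cohomology. The image $\Gamma$ of $\Aut D(X)$ in $O(N)$ has finite index and preserves $\cQ$ \cite[Ch.~16]{Huy}, \cite{HMS09}. Let $\Stab^*(X)$ be the union of the translates of $\Stab^\dagger(X)$ under $\Aut D(X)$.
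\end{pg}

\begin{pg}\label{P:facts}
Stable objects have $v^2\ge-2$. Stability is open and semistability is closed \cite[\S9]{Bri08}. The mass is subadditive in exact triangles \cite[3.3]{Ike}.

For a slicing $\cP$ we write $E_\phi$ for the HN factor of $E$ of phase $\phi$, and $E_J$ for the truncation of $E$ to an interval $J$. These are functorial in $E$. Let $d(\cP,\cP')=\sup_E|\phi^\pm_\cP(E)-\phi^\pm_{\cP'}(E)|$ be the distance of \cite[\S6]{Bri07}. We use three standard facts.
\begin{enumerate}
\item[(a)] Suppose that along a path of stability conditions the phase of $Z_t(u)$ moves at speed at most $\lambda(t)$, for all $u\in N\setminus\{0\}$ with $u^2\ge-2$. Then the endpoints are at distance at most $\int\lambda$.
\item[(b)] Along a path, $m(E)$ grows at rate at most $\sum|\dot Z(G)|$, the sum being over the stable factors $G$ of $E$.
\item[(c)] If $d(\cP,\cP')<\epsilon$ and $J$ contains the $\epsilon$-neighborhood of an interval $I$, then $E$ and its $\cP$-truncation $E_J$ have the same $\cP'$-factors with phase in $I$.
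\end{enumerate}
The first two hold because stable factors remain stable nearby.
\end{pg}

\begin{lem}\label{L:chain}
Let $F$ be simple, $\cP$ a slicing, and $S\in\cP(\theta)$ indecomposable. Let $j\le j'$, and suppose that $g:F\to S[j]$ and $f:S[j']\to F$ induce nonzero maps $F_{\theta+j}\to S[j]$ and $S[j']\to F_{\theta+j'}$, one of which is split. Then $F\simeq S[j]$.
\end{lem}

\begin{proof}
The composite $F\to F[j-j']$ is nonzero on factors of phase $\theta+j$. So $j=j'$, the composite is invertible, and $F$ is a summand of $S[j]$.
\end{proof}

\section{Limits of stability conditions}\label{S:limits}

\begin{pg}\label{P:setup}
Fix $\Omega_0\in\cQ$, with central charge $Z_0$ and plane $P$. The roots in $P^\perp$ span a negative definite space. By $(*)$ they are $\pm\delta_1,\dots,\pm\delta_k$ with the $\delta_i$ mutually orthogonal; possibly $k=0$.

Call the other nonzero $u\in N$ with $u^2\ge-2$ \emph{heavy}. They have $Z_0(u)\neq0$, and only finitely many have $|Z_0(u)|$ below a given bound. Hence $\|u\|\le K|Z_0(u)|$ for a constant $K$.

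The functions $z_i=Z(\delta_i)$ are part of a real analytic coordinate system centered at $\Omega_0$. Let $U$ be the product of a ball and a polydisc in the $z_i$, so small that on $U$ all heavy $u$ satisfy $|Z(u)|>\frac12|Z_0(u)|>|z_i|$. A \emph{sheet} at $\Omega_0$ is a connected component of the preimage of $U$ in $\Stab^*(X)$. Fix a sheet.
\end{pg}

\begin{lem}
There are objects $S_i$ with $v(S_i)=\delta_i$ that are stable throughout the sheet. Every stable object of class $\pm\delta_i$ is a shift of $S_i$, and $\Ext^*(S_i,S_j)=0$ for $i\ne j$.
\end{lem}

\begin{proof}
At a generic point there is a semistable object $S_i$ of class $\delta_i$ \cite[6.8]{BM}. Wherever it is semistable, its stable factors cannot be heavy. As the $\delta_j$ are independent, it is then stable. So it is stable on the whole sheet. Two stable objects of class $\delta_i$ and equal phase have $\chi=2$, so they are isomorphic. Finally, winding $z_i$ around $0$ makes the phase of $S_i$ as large as we like while fixing that of $S_j$.
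\end{proof}

\begin{pg}
The phases of the $S_i$ identify the sheet with the universal cover of $U\setminus\bigcup\{z_i=0\}$. For $\theta\in\R^k$, a \emph{ray of type $\theta$} is a path $\sigma_t$, $0<t\le t_0$, in the sheet such that $\Omega_t$ extends analytically to $t=0$ with value $\Omega_0$, each $\dot z_i(0)$ is nonzero, and the phase of $S_i$ tends to $\theta_i$. Let $\cP_\theta(\phi)$ consist of the objects whose extreme phases both tend to $\phi$.
\end{pg}

\begin{prop}\label{P:limit}
\begin{enumerate}
\item[(i)] $\cP_\theta$ is a slicing that depends only on the sheet and on $\theta$, and $d(\cP_\theta,\cP_{\theta'})\le\max|\theta_i-\theta'_i|$.
\item[(ii)] For $E\in D(X)$ with $\cP_\theta$-factors $E_\phi$, put
$$m_0(E)=\sum|Z_0(E_\phi)|,\qquad w=\sum e^{\ii\pi\phi}v(E_\phi).$$
Along a ray of type $\theta$ with initial tangent $\eta$,
$$m_{\sigma_t}(E)=m_0(E)+t\re(\eta,\bar w)+O(t^2).$$
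\item[(iii)] The number $m_0(E)$ and the set $\{\phi: Z_0(E_\phi)\ne0\}$ are independent of $\theta$.
\item[(iv)] For $\sigma$ in the sheet lying over $\Omega$, we have $m_0(E)\le(1+o(1))\,m_\sigma(E)$ as $\Omega\to\Omega_0$, uniformly in $E$ and in the sheet.
\end{enumerate}
\end{prop}

\begin{proof}
Heavy classes change phase at a speed bounded by a constant times that of $\Omega$. By \ref{P:facts}(a), $d(\sigma_t,\sigma_{t'})=O(|t-t'|)$. Rays of types $\theta$ and $\theta'$ can be joined at time $t$ by a path of length $O(t)$ along which the phases of the $S_i$ vary linearly. So $d(\sigma_t,\sigma'_t)\le\max|\theta_i-\theta'_i|+O(t)$.

Fix a small $t_1$, and consider the $\sigma$ in the sheet with $d(\sigma,\sigma_{t_1})<1/20$. We claim that for these $\sigma$ the number and the classes of the stable factors of $E$ are bounded. By \ref{P:facts}(c) we may replace $E$ by one of finitely many truncations, whose $\sigma$-phases lie in an interval of length $3/10$. Its mass is then bounded, which bounds the heavy factors. Each $S_i$ occurs with only one shift, so its multiplicity is determined by $v(E)$ and the heavy factors. This proves the claim.

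By analyticity, the order of the phases of these finitely many classes is constant along the ray for small $t$. Hence so is the HN filtration of $E$. Grouping together the factors with the same limiting phase gives the $\cP_\theta$-filtration, and (i) follows. A factor $A$ with limiting phase $\phi$ has phase $\phi+O(t)$, so $|Z_t(A)|=\re(e^{-\ii\pi\phi}Z_t(A))+O(t^2)$. This gives (ii).

For $\theta'$ near $\theta$, the claim and \ref{P:facts}(b) give $m_{\sigma_t}(E)-m_{\sigma'_t}(E)=O(t)$. So $m_0(E)$ is locally constant in $\theta$. The phases with $Z_0(E_\phi)\ne0$ therefore lie in a fixed discrete set. If $J$ is an interval containing none of them for $\theta$, then $m_0(E_J)=0$. By \ref{P:facts}(c) the set of these phases is locally constant as well. This proves (iii).

For (iv), scale the coordinates of $\sigma$ to get a ray, whose limit is at distance $\epsilon=o(1)$ from $\sigma$. A $\sigma$-stable object $G$ has $m_0(G)\le|Z_0(G)|/\cos\pi\epsilon$, and $|Z_0(G)|\le(1+o(1))|Z(G)|$. Now use subadditivity.
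\end{proof}

We call $E_\phi$ \emph{heavy} if $Z_0(E_\phi)\ne0$, and \emph{light} otherwise. A light factor is a direct sum of shifts of the $S_i$. If all factors of $E$ above some phase are light, and $S_i[j]$ is the highest shift of $S_i$ occurring in them, then its inclusion lifts to a map $S_i[j]\to E$, by orthogonality. The dual statement holds at the bottom.

\begin{lem}\label{L:inj}
Let $A\in\cP_\theta(\phi)$ and $B\in\cP_\theta(\psi)$ with $\phi\le\psi<\phi+1$. The composition map
$$\bigoplus_S\Hom(A,S)\otimes\Hom(S,B)\to\Hom(A,B)$$
is injective, where $S$ runs through the shifts of the $S_i$ with phase in $[\phi,\psi]$.
\end{lem}

\begin{proof}
Choose $a$ with $a<\phi\le\psi<a+1$, and work in the heart $\cP_\theta(a,a+1]$. Let $I$ be the image of the universal map $A\to L=\bigoplus\Hom(A,S)^*\otimes S$. The phases of $I$ lie in $[\phi,\psi]$. The function $\im(e^{-\ii\pi a}Z_0)$ is nonnegative on the heart and vanishes on $L$, hence on $I$. So $I$ has no heavy factor, and it is a direct summand of $L$. Universality gives $I=L$.

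Dually, $L'=\bigoplus\Hom(S,B)\otimes S\to B$ is injective. So $\Hom(L,L')$ injects into $\Hom(A,B)$.
\end{proof}

\section{A Morse inequality}\label{S:morse}

\begin{pg}
Let $\cP$ be any slicing and let $E,E'\in D(X)$. Represent them by bounded below complexes of injectives, with the HN filtrations given by termwise split subcomplexes. An element of $C=\Hom^\bullet(E,E')$ has \emph{level} at least $s$ if it raises the filtration by at least $s$. The \emph{height} $|x|$ of a nonzero $x\in C^n$ is $n$ plus its level, and $|0|=\infty$. Heights are superadditive under composition. We have
$$H^n(\gr^sC)=\bigoplus_{\psi-\phi=s}\Ext^n(E_\phi,E'_\psi),$$
which by Serre duality vanishes unless $0\le n+s\le2$.

By the normal form for filtered complexes \cite{Bar}, $C$ is a filtered direct sum of two complexes. The first has acyclic associated graded. The second has a finite basis, adapted to the filtration, consisting of cocycles $e$ and of couples $p,dp$ with $|dp|>|p|+1$. We call this a \emph{normal basis}. Its leading terms form a basis of $H^*(\gr C)$, so its heights lie in $[0,2]$. The $e$ form a basis of $\Ext^*(E,E')$.

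For $0<L<1$, let $\nu(L)$ be the number of $e$ with $|e|<L$ plus the number of $p$ with $|p|<L<|dp|-1$.
\end{pg}

\begin{lem}\label{L:count}
Suppose $x_1,\dots,x_r\in C$ satisfy $|x_j|<L<|dx_j|-1$ and have linearly independent leading terms in $H^*(\gr C)$. Then $r\le\nu(L)$.
\end{lem}

\begin{proof}
Project to the second summand and discard basis elements of height at least $L$. The $x_j$ remain independent. No $dp$ is left, since $|dp|>1$. A remaining $p$ can occur in $x_j$ only if $|dp|>L+1$.
\end{proof}

\begin{prop}\label{P:morse}
Let $F$ be simple, let $w=\sum e^{\ii\pi\phi}v(F_\phi)$, and take $C=\Hom^\bullet(F,F)$. Then
$$(w,\bar w)\le v(F)^2-\pi\int_0^1(\nu(L)-1)\sin\pi L\,dL.$$
\end{prop}

Since the identity gives $\nu(L)\ge1$, it follows that $(w,\bar w)\le v(F)^2$.

\begin{proof}
By Riemann--Roch, $-(w,\bar w)=\sum\cos\pi|x|$, summed over a normal basis. A couple $p,dp$ contributes $\pi\int_{|p|}^{|dp|-1}\sin\pi L\,dL$. A cocycle $e$ with $|e|<1$ contributes $-1+\pi\int_{|e|}^1\sin\pi L\,dL$, and any other $e$ contributes at least $-1$.

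Let $A$ be the top factor of $F$. The map $\Hom(F,F)\to\Hom(A,F)$ is injective, so $\Ext^2(F,A)\to\Ext^2(F,F)$ is surjective. Thus the cocycle $e$ of degree $2$ has level at least $0$. It has height $2$ and contributes $+1$. There are $v(F)^2+3$ other cocycles $e$, so
$$-(w,\bar w)\ge\pi\int_0^1\nu(L)\sin\pi L\,dL-v(F)^2-2.$$
Finally, $\pi\int_0^1\sin\pi L\,dL=2$.
\end{proof}

\begin{pg}\label{P:pairs}
Now fix a sheet, take $\cP=\cP_\theta$, and let $F$ be simple with $m_0(F)>0$. Fix $i$ and put $S=S_i$. Summing over a normal basis of $\Hom^\bullet(S,F)$, set
\begin{equation}\label{E:a}
a_i=\sum e^{\ii\pi|x|}=-e^{-\ii\pi\theta_i}(\delta_i,w).
\end{equation}
Let $h_1\le\dots\le h_d$ be the heights of the cocycles $e$ in this basis.

Serre duality is compatible with the maps between the truncations of $F$. Hence a normal basis of $\Hom^\bullet(F,S)$ has cocycles of heights $2-h_s$, and a couple of heights $(\beta,2-\alpha)$ for each couple of heights $(\alpha,2-\beta)$ in $\Hom^\bullet(S,F)$.

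We match some elements $f$ of the first basis with elements $g$ of the second. Each $p$ is matched with the $p$ of the dual couple. For each $s$ with $h_{d+1-s}-h_s>1$, the cocycle of height $h_s$ is matched with the cocycle of height $2-h_{d+1-s}$. Every matched pair $(f_l,g_l)$, of heights $(\alpha_l,\beta_l)$, satisfies
\begin{equation}\label{E:pair}
\alpha_l+\beta_l<1,\qquad |df_l|\ge2-\beta_l,\qquad|dg_l|\ge2-\alpha_l.
\end{equation}
We have $a_i=b_i+u_i$, where $b_i=\sum_l(e^{\ii\pi\alpha_l}+e^{-\ii\pi\beta_l})$ comes from the matched pairs and
\begin{equation}\label{E:u}
u_i=\sum_{s=1}^d\max\Big\{0,\cos\frac{\pi(h_{d+1-s}-h_s)}2\Big\}\,e^{\ii\pi(h_s+h_{d+1-s})/2}
\end{equation}
comes from the remaining cocycles.
\end{pg}

\begin{prop}\label{P:gain}
We have $(w,\bar w)\le v(F)^2-\frac12\sum_i|b_i|^2$. The inequality is strict if $F$ has at least two heavy factors.
\end{prop}

\begin{proof}
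Fix $i$. For two matched pairs with indices $l,l'$, let $x_{ll'}=f_{l'}\circ g_l\in\Hom^\bullet(F,F)$. Put $J_l=[\alpha_l,1-\beta_l]$, and let $\lambda$ be the smaller of the lengths of $J_l$ and $J_{l'}$. By \ref{L:inj}, the $x_{ll'}$ with $\alpha_{l'}+\beta_l<1$ have height $\alpha_{l'}+\beta_l$. Their leading terms are independent, even as $i$ varies. By \eqref{E:pair} and the Leibniz rule,
$$|dx_{ll'}|-1\ge\alpha_{l'}+\beta_l+\lambda.$$
Let $n_i(L)$ be the number of $(l,l')$ with $0<L-\alpha_{l'}-\beta_l<\lambda$.

The identity of a heavy factor does not factor through a light object. So \ref{L:count}, applied to these $x_{ll'}$ together with $\mathrm{id}_F$, gives $\nu(L)\ge1+\sum n_i(L)$. The projection onto a single factor has differential of height greater than $1$. For small $L$ we may therefore replace $\mathrm{id}_F$ by the projections onto all the heavy factors. This makes the bound strict on an interval when there are two such factors.

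By \ref{P:morse} it remains to show that
$$\tfrac12|b_i|^2\le\pi\int_0^1n_i(L)\sin\pi L\,dL.$$
Let $\tau_{ll'}(s)$ be the length of $J_l\cap(J_{l'}+s)$. Since $b_i=-\ii\pi\sum_l\int_{J_l}e^{\ii\pi s}ds$, we have
$$\tfrac12|b_i|^2=\pi^2\sum_{l,l'}\int_0^1\tau_{ll'}(s)\cos\pi s\,ds=-\pi\sum_{l,l'}\int_0^1\tau'_{ll'}(s)\sin\pi s\,ds.$$
The derivative $\tau'_{ll'}(s)$ equals $-1$ when $0<(1-s)-\alpha_{l'}-\beta_l<\lambda$, and is nonnegative almost everywhere else. Substitute $L=1-s$.
\end{proof}

\begin{lem}\label{L:angle}
There is $\theta\in\R^k$ for which every $u_i$ is real and $\le0$.
\end{lem}

\begin{proof}
Fix $i$. The $h_s$ record the jumps of the filtration of $\Ext^*(S,F)$ induced by that of $F$. By \ref{P:limit}(i) they are continuous in $\theta$. So is their median $\mu$, which lies between $h_s$ and $h_{d+1-s}$ for all $s$.

Every nonzero term of \eqref{E:u} has phase within less than $1/2$ of $\mu$. Thus $u_i=|u_i|e^{\ii\pi\vartheta}$ with $|\vartheta-\mu|<1/2$, and $\gamma_i=|u_i|(\vartheta-1)$ is a continuous function of $\theta$. If $d=0$ we put $\gamma_i=0$. It suffices to find a common zero of the $\gamma_i$.

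We claim that all $h_s$ are $0$ when $\theta_i\gg0$, whatever the other coordinates are. The degrees occurring in $\Ext^*(S,F)$ are bounded, and so are the heavy phases of $F$, by \ref{P:limit}(iii). For $\theta_i\gg0$ the leading term of each $e$ therefore involves a light factor above all the heavy ones, and $h_s\in\{0,2\}$. If some $h_s=2$, duality gives a map $F\to S[j]$ that is nonzero on such a factor. The highest shift $S[j']$ occurring in these factors maps to $F$. Then \ref{L:chain} contradicts $m_0(F)>0$. Dually, all $h_s$ are $2$ when $\theta_i\ll0$.

So $\gamma_i$ is $\le0$ on one face of a large cube and $\ge0$ on the opposite face. The Poincar\'e--Miranda theorem gives a common zero.
\end{proof}

\section{Decreasing the mass}\label{S:descent}

\begin{prop}\label{P:descent}
Let $F$ be simple, with $m_0(F)>0$ on a given sheet. There are $\theta\in\R^k$ and a vector $\xi\in N_\C$, in the span of the $\delta_i$ and the $v(F_\phi)$, with the following properties.
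\begin{enumerate}
\item[(i)] $(\Omega_0,\bar\xi)=m_0(F)$.
\item[(ii)] $(\xi,\bar\xi)\le v(F)^2$, with strict inequality if $F$ has at least two heavy factors.
\item[(iii)] Let $\zeta\in N_\C$ be orthogonal to the $\delta_i$, with $\xi+\zeta\perp P$. For $\epsilon>0$, every analytic path from $\Omega_0$ with initial tangent
$$\eta=\xi+\zeta-\epsilon\sum e^{\ii\pi\theta_i}\delta_i$$
lifts to a ray along which the mass of $F$ has initial derivative $\re(\xi+\zeta,\bar\xi)+O(\epsilon)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\theta$ by \ref{L:angle}. By \eqref{E:a},
$$w=w'+\tfrac12\sum a_ie^{\ii\pi\theta_i}\delta_i$$
with $w'$ orthogonal to the $\delta_i$. Put $c_i=\min\{\re a_i,0\}$ and
$$\xi=w'+\tfrac12\sum c_ie^{\ii\pi\theta_i}\delta_i.$$
Statement (i) holds because $Z_0(\delta_i)=0$. By \ref{P:gain},
\begin{align*}
(\xi,\bar\xi)&=(w,\bar w)+\tfrac12\sum(|a_i|^2-c_i^2)\\
&\le v(F)^2+\tfrac12\sum(|a_i|^2-|a_i-u_i|^2-c_i^2)\\
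&=v(F)^2+\tfrac12\sum(2u_i\re a_i-u_i^2-c_i^2).
\end{align*}
As $u_i\le0$, each summand is at most $-(u_i-c_i)^2$. This proves (ii).

Finally, $(\eta,\delta_i)=(2\epsilon-c_i)e^{\ii\pi\theta_i}$, so the path lifts to a ray of type $\theta$. We have $\re(\xi,\bar w)=(\xi,\bar\xi)$ and $(\zeta,\bar w)=(\zeta,\bar\xi)$. So (iii) follows from \ref{P:limit}(ii).
\end{proof}

\begin{pg}\label{P:f}
Let $\fF$ be a nonempty set of objects, and let $\Sigma$ be $\Stab^\dagger(X)$ or $\Stab^*(X)$. Define $f(\Omega_0)$ as the minimum of $m_0(F)$ over all $F\in\fF$ and all sheets at $\Omega_0$ contained in $\Sigma$. The minimum exists, because sums of numbers $|Z_0(u)|$ with $u$ heavy form a discrete set.

By \ref{P:limit}(ii) and (iv), $f$ is lower semicontinuous on $\cQ$. Its infimum is the infimum of the masses $m_\sigma(F)$ with $\sigma\in\Sigma$ and $F\in\fF$. Also $f(\Omega)\le m_\sigma(F)$ whenever $\sigma\in\Sigma$ lies over $\Omega$ and $F\in\fF$.
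\end{pg}

\begin{proof}[Proof of \ref{T:mass}]
Take $\fF=\{F\}$ and $\Sigma=\Stab^\dagger(X)$, and let $0<\kappa<1$. By Ekeland's principle \cite{Eke} there is $\Omega_0\in\cQ$ with
$$f(\Omega)\ge f(\Omega_0)-\kappa\operatorname{dist}(\Omega,\Omega_0)\quad\text{for all }\Omega.$$
Suppose that $f(\Omega_0)>0$, and apply \ref{P:descent} on a minimizing sheet. Write $\xi=\xi_P+\xi^\perp$ according to $P\oplus P^\perp$, and let $\ell$ be the length of $\xi^\perp$. Take $\zeta=-\xi_P$ and let $\epsilon\to0$. The mass has derivative $-\ell^2$ in a direction of length $\ell$, so $\ell\le\kappa$.

On the other hand, \ref{P:descent}(i) gives $(\xi_P,\bar\xi_P)\ge\frac12f(\Omega_0)^2$. So \ref{P:descent}(ii) gives
\begin{equation}\label{E:final}
\tfrac12f(\Omega_0)^2-v(F)^2\le\ell^2\le\kappa^2.
\end{equation}
Now let $\kappa\to0$.
\end{proof}

\section{Proof of \ref{T:main}}\label{S:proof}

\begin{pg}\label{P:zero}
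If $F$ is simple and $m_0(F)=0$ on some sheet, then $F$ is a shift of some $S_i$. Indeed, all factors of $F$ are light, and we can apply \ref{L:chain} to the highest and lowest shifts of an $S_i$ occurring in them.
\end{pg}

\begin{pg}
We first prove (ii). Let $F$ be spherical of class $\delta$, and let $f$ be as in the proof of \ref{T:mass}. Since \eqref{E:final} is impossible when $v(F)^2=-2$, the function $f$ has a zero. By \ref{P:zero}, $F$ is stable on a sheet of $\Stab^\dagger(X)$ at each zero of $f$.

The zero set of $f$ is closed and contained in $\cQ\cap\delta^\perp$. It is also open there, because $F$ has mass $|Z(\delta)|$ on such a sheet. As $\cQ\cap\delta^\perp$ is connected, $f$ vanishes on all of it.

Let $F'$ be another spherical object of class $\delta$. Then $F$ and $F'$ are stable for stability conditions $\sigma$ and $\sigma'$ over one point of $\cQ$. Let $\Phi$ be a deck transformation taking $\sigma$ to $\sigma'$. Then $\Phi(F)$ and $F'$ are stable of class $\delta$, so they differ by an even shift. The last assertion of (ii) holds because $\Gamma$ has finitely many orbits on roots \cite[9.11]{Bor}.
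\end{pg}

\begin{pg}
For (i), let $\fF$ be the set of point objects that are not of the form $\Phi(\cO_y)$, and suppose that it is nonempty. It is invariant under $\Aut D(X)$. Define $f$ using $\Sigma=\Stab^*(X)$. Then $f$ is $\Gamma$-invariant and positive (\ref{P:zero}), with infimum $0$ (\ref{T:mass}). We first find a submanifold on which $f$ attains a minimum.

For $\Omega\in\cQ$, let $R(\Omega)\subset N_\R$ be the span of the lattice vectors of norm less than $1/2$. It is totally isotropic, since the pairing is integral. For the same reason it is orthogonal to every $u\in N$ with $u^2\ge-2$ and $|Z(u)|<1$, as these have $\|u\|<2$. Among the points with $f<1$, choose $\Omega_1$ such that $R=R(\Omega_1)$ has maximal dimension. Put
$$H=\{\Omega\in\cQ: Z|_R=Z_1|_R\}.$$
This is an analytic submanifold, because $R$ meets every positive plane trivially.

The norm on $R$ is the same at all points of $H$. By maximality, $R(\Omega)=R$ wherever $f<1$ on $H$. So at these points the norms of nonzero lattice vectors are uniformly bounded below.

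Let $\Omega_n$ be a minimizing sequence for $f|_H$. By Mahler's criterion \cite[8.2]{Bor}, after passing to a subsequence, $\gamma_n\Omega_n$ converges for some $\gamma_n\in\Gamma$. The $\gamma_n$ take a basis of $R\cap N$ to bounded vectors, so we may assume that $\gamma_n|_R$ is constant. Multiplying by $\gamma_1^{-1}$, we may assume that it is the identity. Then $\gamma_n\Omega_n\in H$, and by semicontinuity $f|_H$ attains its minimum at the limit $\Omega_0$.

Apply \ref{P:descent} to a minimizing $F\in\fF$ and sheet at $\Omega_0$. Since $m_0(F)<1$, the $\delta_i$ and the $v(F_\phi)$ are orthogonal to $R$, and hence so is $\xi$. Let $\xi_0$ be the orthogonal projection of $\xi$ to $(P\cap R^\perp)\otimes\C$. The pairing of $R$ with $P/(P\cap R^\perp)$ is perfect, so there is $r\in R\otimes\C$ with $\xi-\xi_0+r\perp P$.

For $\zeta=r-\xi_0$ the vector $\eta$ of \ref{P:descent}(iii) is tangent to $H$. Minimality gives
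$$0\le\re(\xi+\zeta,\bar\xi)=(\xi,\bar\xi)-(\xi_0,\bar\xi_0)\le(\xi,\bar\xi).$$
Since $v(F)^2=0$, \ref{P:descent}(ii) shows that $F$ has only one heavy factor. By \ref{P:limit}(iii) this is so for every $\theta$.
\end{pg}

\begin{pg}
Next we reduce to a semistable object. After rotating, the heavy phase is $0$. Write $\Omega_0=x+\ii y$. Consider the ray of type $0$ with constant imaginary part $y$ and with real part proportional to $x-t\sum\delta_i$. For small $t$ all HN factors of $F$ are orthogonal to $y$, so their phases are integers.

Fix such a stability condition $\sigma$, and let $\cA$ be its finite length abelian category of semistable objects of phase $0$. The factors of $F$ are $A_j[j]$ with $A_j\in\cA$, and $A_j$ is a sum of objects $S_i$ for $j\ne0$.

For a spherical stable $G\in\cA$, let $T_G$ be the twist \cite{ST}, defined by the triangle $\Ext^*(G,M)\otimes G\to M\to T_GM$. We have $T_GG=G[-1]$. For $M\in\cA$, the object $T_GM$ has a factor in $\cA$ and the factor $\Hom(M,G)^*\otimes G[-1]$, and no others. Dually, the only factor of $T_G^{-1}M$ outside $\cA$ is $\Hom(G,M)\otimes G[1]$.

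Let $n_i^\pm$ be the largest $j>0$ such that $S_i$ occurs in $A_{\pm j}$, or $0$ if there is none. Suppose that $n_i^+>0$, and put $S=S_i$. Then $\Hom(F,S[j])=0$ for $j\le0$. Otherwise, for the least such $j$ a nonzero map would be nonzero on $A_j[j]$, contradicting \ref{L:chain}.

Consider $T_SF\in\fF$. The twist lowers the phases of the shifts of $S$ by one and fixes the other $S_{i'}$. So the factors of $T_SF$ of nonzero phase are again sums of shifts of $S_1,\dots,S_k$. The number $n_i^+$ has dropped, and the $n_{i'}^\pm$ with $i'\neq i$ have not increased. Moreover, $\Hom(T_SF,S[j])=\Hom(F,S[j+1])=0$ for $j<0$, so now $n_i^-=0$.

If $n_i^->0$ we use $T_S^{-1}$ in the same way. After finitely many steps we obtain an object of $\fF$ in $\cA$.
\end{pg}

\begin{pg}\label{P:step3}
Choose $F\in\fF\cap\cA$ of minimal length. Let $G_1,\dots,G_r$ be its distinct stable factors, with multiplicities $n_i$. We show that $F$ is stable for $\sigma$ or for a nearby stability condition, which need not be normalized.

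First, $\chi(G_i,F)\le0$ for all $i$. This is automatic if $G_i$ is not spherical. If $G_i$ is spherical and $\chi(G_i,F)>0$, then exactly one of $\Hom(G_i,F)$ and $\Hom(F,G_i)$ is nonzero, since $F$ is simple. One of $T_{G_i}^{\pm1}F$ then lies in $\cA$ and is shorter than $F$, which is impossible. As $\chi(F,F)=0$, we conclude that $\chi(G_i,F)=0$ for all $i$.

Put $e_{ij}=\dim\Ext^1(G_i,G_j)=(v(G_i),v(G_j))$ for $i\ne j$. Since $F$ is indecomposable, the graph with an edge wherever $e_{ij}\ne0$ is connected. If some $G_i$ is not spherical, then $\chi(G_i,F)=0$ forces it to be an isolated vertex. Then $F$ is an iterated self-extension of $G_i$, so $F=G_i$ is stable.

Otherwise $2n_i=\sum_{j\ne i}e_{ij}n_j$ for all $i$, and $e_{ij}\ne1$ by $(*)$. Looking at the smallest $n_i$, we find $r=2$, $e_{12}=2$ and $n_1=n_2$. Neither $G_i$ is both a subobject and a quotient of $F$. Number them so that $G_2$ is a subobject and $G_1$ is a quotient.

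We claim that every subobject $B\subset F$ has multiplicities $b_1\le b_2$. Consider all simple objects of $\cA$ having only the factors $G_1,G_2$, with equal multiplicities, each with its own numbering. Take a counterexample $B\subset F'$ with $B$ of minimal length, and put $T=T_{G_1}^{-1}$. Then $TB$ and $TF'$ lie in $\cA$, and $TB$ has multiplicities $(2b_2-b_1,b_2)$. The object $TF'$ is of the same kind as $F'$, with the opposite numbering because $\Hom(TF',G_1)=0$. The kernel of $TB\to TF'$ is a sum of copies of $G_1$. So the image is a shorter counterexample, and the claim follows.

Perturb $\sigma$ so that $G_2$ has smaller phase than $G_1$. For small perturbations, semistability of $F$ can be tested on its subobjects in $\cA$ \cite[\S2]{BB}. So $F$ stays semistable. Its stable factors now have classes proportional to the isotropic vector $v(G_1)+v(G_2)$. There are therefore no extensions between distinct ones, and $F$ is stable as before.
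\end{pg}

\begin{pg}
Applying an autoequivalence and perturbing, we may assume that $F$ is stable for a generic $\sigma\in\Stab^\dagger(X)$. Write $v(F)=nv_0$ with $v_0$ primitive and $n>0$. By \cite[7.2]{BM}, the $\sigma$-stable objects of class $v_0$ with the phase of $F$ are the objects $\Phi(\cO_y)$, for an equivalence $\Phi:D(Y,\alpha)\to D(X)$ with a twisted K3 surface.

Some $\Ext^*(F,\Phi(\cO_y))$ is nonzero. Non-isomorphic stable objects of equal phase with $\chi=0$ have no nonzero $\Ext$-groups, so $F\simeq\Phi(\cO_y)$. This contradicts $F\in\fF$ and proves (i). \qed
\end{pg}

\begin{thebibliography}{99}

\bibitem{BDL} A. Bapat, A. Deopurkar and A. M. Licata, \emph{Spherical objects and stability conditions on 2-Calabi--Yau quiver categories}, arXiv:2108.09155.

\bibitem{Bar} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. \textbf{21} (1994), 93--115.

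\bibitem{BB} A. Bayer and T. Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. \textbf{166} (2017), 75--124.

\bibitem{BM} A. Bayer and E. Macr\`\i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014), 707--752.

\bibitem{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{Bri07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem{Bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008), 241--291.

\bibitem{dJO} A. J. de Jong and M. Olsson, \emph{Point objects on abelian varieties}, arXiv preprint, 2022.

\bibitem{Eke} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{FLL} Y.-W. Fan, T.-J. Lee and C. Li, \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.

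\bibitem{HW} W. Hara and M. Wemyss, \emph{Spherical objects in dimensions two and three}, arXiv:2205.11552.

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem{HMS08} D. Huybrechts, E. Macr\`\i\ and P. Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008), 134--162.

\bibitem{HMS09} D. Huybrechts, E. Macr\`\i\ and P. Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. \textbf{149} (2009), 461--507.

\bibitem{Ike} A. Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. \textbf{244} (2021), 136--157.

\bibitem{IU} A. Ishii and H. Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005), 385--435.

\bibitem{MMS} E. Macr\`\i, S. Mehrotra and P. Stellari, \emph{Inducing stability conditions}, J. Algebraic Geom. \textbf{18} (2009), 605--649.

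\bibitem{Mor} D. R. Morrison, \emph{On K3 surfaces with large Picard number}, Invent. Math. \textbf{75} (1984), 105--121.

\bibitem{Muk} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in Vector bundles on algebraic varieties (Bombay, 1984), Tata Inst. Fund. Res., 1987, 341--413.

\bibitem{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\end{thebibliography}

\end{document}
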